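# The critical modulus for harmonic homeomorphisms between doubly connected domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a closed annulus has an essential harmonic embedding *into* a ring domain $Y$, then its interior has a harmonic homeomorphism *onto* $Y$. No regularity of $Y$ is assumed. Existence of harmonic homeomorphisms onto $Y$ is therefore governed by one critical modulus, which increases with $Y$. This proves the Domain Comparison Principle of Iwaniec, Kovalev and Onninen and their conjectured Nitsche bound for non-surjective embeddings. It also proves their Target Comparison Principle away from the critical modulus, where we show that it can fail. We show that the critical modulus strictly exceeds the affine modulus whenever the latter is finite, answering the questions of Kovalev and Li, and we give a sharp geometric upper bound for it. Finally, we disprove the generalized Nitsche conjecture and find the correct order of the bound.

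## 1. Introduction

A *ring* is a doubly connected domain $Y\subset\mathbb C$ of finite conformal modulus, where $\operatorname{Mod}\{r<|w|<R\}=\log(R/r)$. It need not be bounded. Its *hole* is the component of $\widehat{\mathbb C}\setminus Y$ not containing $\infty$. Its *affine modulus* $\operatorname{Mod}_{\rm aff}Y$ is the supremum of $\operatorname{Mod}\phi(Y)$ over invertible real-affine maps $\phi$. An embedding of one ring in another is *essential* if it is a homotopy equivalence. We write $Y\prec Y'$ for an essential inclusion.

The harmonic mapping problem asks for which rings $X,Y$ there is a harmonic homeomorphism of $X$ onto $Y$.

### Previous results

Put $\tau=\operatorname{Mod}X$.

**(A)** If $Y$ is a round annulus, such a map exists if and only if $\operatorname{Mod}Y\ge\log\cosh\tau$. This is Nitsche's conjecture, proved by Iwaniec, Kovalev and Onninen [8].

**(B)** Such a map exists if $\tau<\operatorname{Mod}_{\rm aff}Y$. This is [9, Theorem 1.4], with one case supplied by Kovalev and Li [11].

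**(C)** If such a map exists, then $\operatorname{Mod}_{\rm aff}Y$ is at least an explicit function of $\tau$ [9, Theorem 1.2]. That function has order $\tau e^{-\pi^2/\tau}$ as $\tau\to0$ and equals $(1-o(1))\tau$ as $\tau\to\infty$.

**(D)** If $Y$ is Dini-smooth, such a map exists for $\operatorname{Mod}Y<\tau<\operatorname{Mod}Y+\varepsilon(Y)$ [11].

Energy-minimal maps are studied in [7], and maps between Teichmüller rings in [2]. For general $Y$ it was not known that the admissible values of $\tau$ form an interval. The following were posed in [9] as Problems 1.5 and 1.6 and Conjecture 1.3. In each, a harmonic homeomorphism $X\to Y$ is given.

- *Domain Comparison Principle:* if $X'\prec X$, there is a harmonic homeomorphism $X'\to Y$.
- *Target Comparison Principle:* if $Y\prec Y'$, there is a harmonic homeomorphism $X\to Y'$.
- *Generalized Nitsche conjecture:* $\operatorname{Mod}_{\rm aff}Y\ge\log\cosh\tau$.

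The paper [9] also asks whether equality suffices in (B). Kovalev and Li ask whether (D) holds for every ring [11, Problem 1 and Question 1]. We settle all of these questions.

### New results

We work on the cylinder $\mathbb C/2\pi i\mathbb Z$ with coordinate $z=t+i\theta$. The annulus $A_\tau=\{0<t<\tau\}$ has modulus $\tau$. Define
$$M(Y)=\sup\{\tau:\ \text{there is an essential harmonic embedding of }A_\tau\text{ into }Y\}.$$
Clearly $M$ is affine invariant, is monotone under $\prec$, and satisfies $M\ge\operatorname{Mod}_{\rm aff}$. The definition imposes no boundary condition and depends only on compact subsets of $Y$. Our main theorem says that $M$ nevertheless decides the existence of surjective maps.

**Theorem 1.** *Let $X,Y$ be rings. A harmonic homeomorphism of $X$ onto $Y$ exists if $\operatorname{Mod}X<M(Y)$, and does not exist if $\operatorname{Mod}X>M(Y)$. If $\operatorname{Mod}Y\le\operatorname{Mod}X<M(Y)$, it can be chosen quasiconformal.*

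**Corollary.**

1. *The Domain Comparison Principle holds.*
2. *The Target Comparison Principle holds unless $\operatorname{Mod}X=M(Y)=M(Y')$.*
3. *If $h:X\to\mathbb C\setminus\{0\}$ is harmonic, injective and not null-homotopic, then $\sup|h|\ge\cosh(\operatorname{Mod}X)\,\inf|h|$.*

*Proof.* In (1), either $X'$ is conformally equivalent to $X$, or $\operatorname{Mod}X'<\operatorname{Mod}X\le M(Y)$. In (2), $\operatorname{Mod}X\le M(Y)\le M(Y')$. In (3) we may assume that $r=\inf|h|>0$ and $R=\sup|h|<\infty$. Then $h$ embeds $X$ essentially in $Y=\{r<|w|<R\}$, and Theorem 1 together with (A) gives $\cosh M(Y)=R/r$. ∎

Targets of infinite modulus in (1) are already covered by [9, Theorem 1.4]. Statement (3) is the injective half of the conjecture at the end of the introduction of [10]. It was known when the hole of $h(X)$ is a disc centred at $0$ [8]. The non-injective half, with $\cosh(\frac12\operatorname{Mod}X)$, was recently proved by Deng, Li, Liu and Ma [3].

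**Theorem 2.** *For every $m>0$ there is $\varepsilon(m)>0$ such that $M(Y)\ge m+\varepsilon(m)$ for every ring $Y$ with $\operatorname{Mod}_{\rm aff}Y\ge m$.*

Thus equality suffices in (B). Moreover, (D) holds for all rings, with $\varepsilon$ depending only on the modulus.

Let $\Lambda(a)=\frac\pi2\mathsf K(\sqrt{1-a^2})/\mathsf K(a)$, where $\mathsf K$ is the complete elliptic integral of the first kind. This is the modulus of the Grötzsch ring $\mathbb D\setminus[0,a]$. It decreases from $\infty$ to $0$ on $(0,1)$. For $0<a<1$ consider the slit square, hexagon and strip
$$R_a=\{|x|<1,\ |y|<1\}\setminus[-a,a],$$
$$H_a=\{|x|<1,\ |x|+|y|<2\}\setminus[-a,a],\qquad S_a=\{|x|<1\}\setminus[-a,a].$$

**Theorem 3.**

1. *Let $Y$ be a ring with hole $E$, and let $\ell$ be a nonzero real-linear functional. If the ratio of lengths $a=|\ell(E)|/|\ell(Y)|$ is positive, then $M(Y)\le\Lambda(a)$.*
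2. *There is a harmonic homeomorphism of $A_{\Lambda(a)}$ onto $R_a$. Hence $M(Y)=\Lambda(a)$ for every ring with $R_a\subset Y\subset S_a$.*
3. *There is no harmonic homeomorphism of $A_{\Lambda(a)}$ onto $H_a$.*

Since $R_a\prec H_a$, the exception in part (2) of the Corollary is necessary.

Let $\Psi(\tau)$ be the infimum of $\operatorname{Mod}_{\rm aff}h(A_\tau)$ over injective harmonic maps $h$. The generalized Nitsche conjecture asserts that $\Psi=\log\cosh$.

**Theorem 4.** *For every $\tau>0$ we have $\tau-32\le\Psi(\tau)<\log\cosh\tau$. There are absolute constants $c,C>0$ such that*
$$c\,e^{-\pi^2/(2\tau)}\le\Psi(\tau)\le C\,e^{-\pi^2/(2\tau)},\qquad 0<\tau\le1.$$

In particular, whenever the affine modulus is finite,
$$\operatorname{Mod}_{\rm aff}Y<M(Y)\le\operatorname{Mod}_{\rm aff}Y+32 .$$
We do not obtain a closed formula for $M(Y)$ for general $Y$. Section 6 shows that the comparison principles fail in higher connectivity.

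## 2. From embeddings to homeomorphisms

By Lewy's theorem [4], a sense-preserving injective harmonic map satisfies
$$\overline{f_{\bar z}}=\omega f_z \tag{1}$$
with $\omega$ holomorphic and $|\omega|<1$. We call $\omega$ its *dilatation*. Conversely, for such $\omega$, every $W^{1,2}_{\rm loc}$ solution of (1) is harmonic. Indeed, differentiation in the sense of distributions gives $\overline{f_{z\bar z}}=\omega f_{z\bar z}$, so $(1-|\omega|^2)f_{z\bar z}=0$.

Given an embedding with dilatation $\omega$, we will find a surjective map with dilatation $s\omega$ for some $s\in[0,1]$. Solving quasilinear Beltrami equations by Schauder's theorem is classical, and harmonic maps with prescribed dilatation were constructed by Hengartner and Schober [6]. On an annulus the difficulty is to control the modulus of the source. We do this with the following index count, which is in the spirit of He and Schramm [5].

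**Lemma 1.** *Let $f:A_T\to Y$ be a homeomorphism onto a ring. Let $h:A_T\to Y$ be an embedding, homotopic to $f$, whose image is relatively compact in $Y$. If $f$ and $h$ solve (1) with the same holomorphic $\omega$, $|\omega|<1$, then $f(z)\ne h(z)$ for every $z\in A_T$.*

*Proof.* Since $f$ is proper, for $t$ near $0$ or $T$ the Jordan curves $f(t+i\,\cdot)$ and $h(t+i\,\cdot)$ are disjoint. Both wind about the hole of $Y$ with the same winding number $\sigma=\pm1$, independent of $t$. So one curve lies inside the other. Contract the inner curve to a point inside the outer one. This shows that $g=f-h$ has winding number $\sigma$ about $0$ on this circle, whichever curve is the outer one.

The function $g$ solves (1) and does not vanish near $\partial A_T$. At a zero $z_0$ it has an expansion
$$g(z)=c(z-z_0)^n+\overline{\omega(z_0)\,c(z-z_0)^n}+O(|z-z_0|^{n+1}),\qquad c\ne0,\ n\ge1 .$$
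Thus each zero is isolated and has positive index. The sum of the indices is $\sigma-\sigma=0$, so there are no zeros. ∎

### The Beltrami equation on an annulus

Fix $m>0$ and $k<1$, and put $K=(1+k)/(1-k)$. Let $\mathcal B$ be the affine Banach space of continuous functions $G$ on the strip $\{0\le\operatorname{Re}\zeta\le m\}$ that satisfy $G(\zeta+2\pi i)=G(\zeta)+2\pi i$, with the uniform metric.

For each measurable $\mu$ on $A_m$ with $|\mu|\le k$, there is a unique $W^\mu\in\mathcal B$ that fixes $0$ and induces a quasiconformal homeomorphism of $A_m$ onto some $A_{T(\mu)}$ with $W^\mu_{\bar\zeta}=\mu W^\mu_\zeta$. It has these properties:

- $T(0)=m$ and $T(\mu)\le Km$;
- the maps $W^\mu$ form a relatively compact subset of $\mathcal B$;
- $W^\mu$ and $T(\mu)=\operatorname{Re}W^\mu(m)$ depend continuously on $\mu\in L^\infty$.

These are standard consequences of the measurable Riemann mapping theorem [1]. One extends $\mu$ to $\mathbb C$ by periodicity and by reflection in the lines $\operatorname{Re}\zeta\in m\mathbb Z$, and takes the solution fixing $0$ and $2\pi i$.

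Now let $\Phi:A_m\to Y$ be a conformal homeomorphism, and put
$$b=\Phi'/\overline{\Phi'} .$$

**Lemma 2.** *Let $\omega$ be holomorphic on $A_T$ with $|\omega|\le k$. Suppose that a quasiconformal homeomorphism $G:A_m\to A_T$ has Beltrami coefficient $-\overline{(\omega\circ G)\,b}$. Then $f=\Phi\circ G^{-1}$ solves (1). Hence $f$ is a quasiconformal harmonic homeomorphism of $A_T$ onto $Y$.*

*Proof.* For $F=G^{-1}$ we have $F_z=\overline{G_\zeta}/J_G$ and $F_{\bar z}=-G_{\bar\zeta}/J_G$ almost everywhere. So $\overline{F_{\bar z}}=\omega\,(b\circ F)F_z$. Multiply by $\overline{\Phi'\circ F}$. ∎

### Proof of Theorem 1

Nonexistence follows from the definition of $M$. Put $\tau=\operatorname{Mod}X$ and $m=\operatorname{Mod}Y$. By (B) we may assume that $m\le\tau<M(Y)$, and we may take $X=A_\tau$.

There is an essential harmonic embedding $h$ of a neighbourhood of $\overline{A_\tau}$ into $Y$. Replacing $h(z)$ by $h(\bar z)$ if necessary, we make $h$ sense-preserving. Replacing $\Phi(\zeta)$ by $\Phi(m-\zeta)$ if necessary, we arrange that $h$ and $\Phi$ send circles oriented by increasing $\theta$ to homotopic loops in $Y$.

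The dilatation $\omega$ of $h$ satisfies $|\omega|\le k<1$ on $\overline{A_\tau}$. Extend it continuously from $\overline{A_\tau}$ to the cylinder by making it independent of $t$ for $t\le0$ and for $t\ge\tau$. Let $\gamma:[0,\tau]\to\{0<\operatorname{Re}\zeta<m\}$ be a continuous path with
$$\Phi(\gamma(r))=h(r).$$

We define a self-map $(G,s,r)\mapsto(\tilde G,\tilde s,\tilde r)$ of $\mathcal B\times[0,1]\times[0,\tau]$. Put $\mu=-s\,\overline{(\omega\circ G)\,b}$ and
$$\begin{aligned}
\tilde G&=W^\mu-i\operatorname{Im}W^\mu(\gamma(r)),\\
\tilde s&=\text{the point of $[0,1]$ nearest to } s+\tau-T(\mu),\\
\tilde r&=\min\{\tau,\ \operatorname{Re}W^\mu(\gamma(r))\}.
\end{aligned}$$
The extended $\omega$ is uniformly continuous, so this map is continuous. Its range is relatively compact. By Schauder's theorem it has a fixed point $(G,s,r)$. Then $G$ maps $A_m$ quasiconformally onto $A_T$, where $T=T(\mu)$, with Beltrami coefficient $\mu$.

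Suppose that $T>\tau$. Then $\tilde s=s$ forces $s=0$. Hence $\mu=0$ and $T=m\le\tau$, a contradiction.

Suppose that $T<\tau$. Then $s=1$. By Lemma 2, the homeomorphism $f=\Phi\circ G^{-1}:A_T\to Y$ solves the same equation (1) as $h$. It is homotopic to $h|_{A_T}$. The equations $\tilde G=G$ and $\tilde r=r$ give $G(\gamma(r))=r$. In particular $0<r<T$, and
$$f(r)=\Phi(\gamma(r))=h(r).$$
This contradicts Lemma 1.

Therefore $T=\tau$. Lemma 2, applied to $s\omega$, gives a quasiconformal harmonic homeomorphism of $A_\tau$ onto $Y$. ∎

## 3. Proof of Theorem 2

We keep the notation $\Phi$ and $b$. The next lemma provides a dilatation that changes the modulus to first order, however rough $\partial Y$ may be.

**Lemma 3.** *There is $n\in\mathbb Z$ with $\int_{A_m}e^{n\zeta}\,b\,dA\ne0$.*

*Proof.* Suppose that all these integrals vanish. The potential
$$V(z)=\frac1{2\pi}\int_{A_m}b(\zeta)\coth\frac{z-\zeta}2\,dA(\zeta)$$
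is continuous on the cylinder and satisfies $V_{\bar z}=b$ in $A_m$. Expanding the kernel in exponentials shows that $V=0$ outside $A_m$.

Near its pole the kernel is $1/(\pi(z-\zeta))$ plus a smooth function. By scaling,
$$\int_{\mathbb C}\Big|\frac1{w+\delta}+\frac1{w-\delta}-\frac2w\Big|\,dA(w)=C\delta .$$
Hence $|V(z+\delta)+V(z-\delta)-2V(z)|\le C\delta$ for $z\in\partial A_m$ and $0<\delta\le m/2$. Two of these three terms vanish. So, writing $\delta=\min(t,m-t)$, we have
$$|V|\le C\delta\quad\text{in }A_m .$$

Apply Koebe's distortion theorem in discs of a fixed radius that are internally tangent to $\partial A_m$. Their centres lie in a compact subset of $A_m$, so
$$|\Phi'|\ge c\delta,\qquad|\Phi''/\Phi'|\le C/\delta .$$
Thus $q=V/\Phi'$ is bounded. It is harmonic, because $q_{\bar z}=1/\overline{\Phi'}$ is antiholomorphic.

Put $I(t)=\int_0^{2\pi}\log^2|\Phi'(t+i\theta)|\,d\theta$. Then
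$$I''(t)=2\int_0^{2\pi}|\Phi''/\Phi'|^2d\theta\le C\delta^{-2},$$
so $I(t)\le C\log(1/\delta)$ for small $\delta$. By Chebyshev's inequality, the set of $\theta$ where $|\Phi'|<\sqrt\delta$ has measure $O(1/\log(1/\delta))$. Off this set, $|q|\le C\sqrt\delta$.

It follows that $\int_0^{2\pi}|q(t+i\theta)|\,d\theta$ tends to $0$ at both ends of $(0,m)$. This integral is convex in $t$, since $|q|$ is subharmonic. So $q\equiv0$, which contradicts $q_{\bar z}\ne0$. ∎

**Lemma 4.** *Every ring satisfies $M(Y)>\operatorname{Mod}Y$.*

*Proof.* By Lemma 3 there is $\omega(\zeta)=ce^{n\zeta}$, with $c\in\mathbb C$, such that $|\omega|\le1$ on $\overline{A_{2m}}$ and $\int_{A_m}\omega b\,dA=-\eta<0$.

For $0<\epsilon\le1/3$, consider the map $G\mapsto W^\mu$ with $\mu=-\epsilon\,\overline{(\omega\circ G)\,b}$. It sends the closed convex set $\{G\in\mathcal B:0\le\operatorname{Re}G\le2m\}$ into itself. Schauder's theorem gives a fixed point $G_\epsilon:A_m\to A_{T_\epsilon}$, with Beltrami coefficient $\mu_\epsilon$. By Lemma 2, $T_\epsilon\le M(Y)$.

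As $\epsilon\to0$, $G_\epsilon$ tends uniformly to the identity. Hence $\operatorname{Re}\int\mu_\epsilon\,dA=\epsilon\eta+o(\epsilon)$. Testing the capacity of $A_{T_\epsilon}$ with the function $m^{-1}\operatorname{Re}G_\epsilon^{-1}$ gives
$$\frac{2\pi}{T_\epsilon}\le\frac1{m^2}\int_{A_m}\frac{|1-\mu_\epsilon|^2}{1-|\mu_\epsilon|^2}\,dA=\frac{2\pi}m-\frac{2\eta}{m^2}\,\epsilon+o(\epsilon).$$
So $T_\epsilon>m$ for small $\epsilon$. ∎

Suppose now that Theorem 2 fails for some $m$. After affine changes of variable, there are rings $Y_j$ with
$$m-1/j<m_j:=\operatorname{Mod}Y_j\le M(Y_j)<m+1/j .$$
After similarities, the conformal maps $\Phi_j:A_{m_j}\to Y_j$ satisfy $\Phi_j(m/2)=0$ and $\Phi_j'(m/2)=1$. By Koebe's theorem, a subsequence converges locally uniformly to a univalent map $\Phi$ on $A_m$. Put $Y=\Phi(A_m)$.

By Lemma 4, for some $\tau>m$ there is an essential harmonic embedding $h$ of a neighbourhood of $\overline{A_\tau}$ into $Y$. For large $j$ in the subsequence, the compact set $h(\overline{A_\tau})$ lies in $Y_j$, and $\Phi_j^{-1}\to\Phi^{-1}$ uniformly on it. Thus $h$ is also essential in $Y_j$, and $M(Y_j)\ge\tau$. This contradicts $M(Y_j)\to m$. ∎

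## 4. Proof of Theorem 3

Like the argument of [3] for round annuli, this proof uses monotonicity of Poisson kernels. Here we test a single coordinate at two boundary points.

Let $p_0(t,\theta)$ and $p_1(t,\theta)$ be the Poisson kernels of $A_\tau$ for the circles $t=0$ and $t=\tau$. Their masses are $1-t/\tau$ and $t/\tau$. Periodizing the Poisson kernel of a strip shows that $p_0/t\to Q$ and $p_1/t\to P$ as $t\to0$, locally uniformly for $\theta\notin2\pi\mathbb Z$, where
$$Q(\theta)=\frac\pi{4\tau^2}\sum_{j\in\mathbb Z}\sinh^{-2}\frac{\pi(\theta+2\pi j)}{2\tau},\qquad
P(\theta)=\frac\pi{4\tau^2}\sum_{j\in\mathbb Z}\cosh^{-2}\frac{\pi(\theta+2\pi j)}{2\tau}.$$
Up to additive constants, these are $\wp(\theta)/\pi$ and $-\wp(\theta+i\tau)/\pi$, where $\wp$ has periods $2\pi$ and $2i\tau$. By the classical monotonicity of $\wp$ along the half-period rectangle, $P$ and $Q$ are even and strictly decreasing on $(0,\pi)$.

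**Part (1).** Let $h:A_\tau\to Y$ be an essential harmonic embedding. Replacing $Y$ by $h(A_\tau)$ can only increase $a$. So we may assume that $h$ is onto, and that the end $t=0$ corresponds to $E$.

Write $\ell(E)=[\alpha,\beta]$ and $\ell(Y)=(A,B)$. The bounded harmonic function $u=\ell\circ h$ has boundary values $u_0\in[\alpha,\beta]$ and $u_1\in[A,B]$, and
$$u-\beta=(B-\beta)\frac t\tau-p_0*(\beta-u_0)-p_1*(B-u_1). \tag{2}$$

A point of $E$ where $\ell=\beta$ is a limit of points of $Y$ where $\ell>\beta$. So there are points $t_j+i\theta_j\to i\theta_+$ at which $u>\beta$. Evaluate (2) there, divide by $t_j$, and apply Fatou's lemma. Treat $\alpha$ in the same way, obtaining a point $\theta_-$. With $P_\pm=P(\cdot-\theta_\pm)$ and $Q_\pm=Q(\cdot-\theta_\pm)$, we get
$$\int Q_+(\beta-u_0)+\int P_+(B-u_1)\le\frac{B-\beta}\tau,\qquad
\int Q_-(u_0-\alpha)+\int P_-(u_1-A)\le\frac{\alpha-A}\tau .$$
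Adding these and dividing by $B-A$ gives
$$a\int\min(Q_+,Q_-)+\int\min(P_+,P_-)\le\frac{1-a}\tau. \tag{3}$$

Let $d\in[0,\pi]$ be the distance between $\theta_+$ and $\theta_-$ on the circle. The left side of (3) equals $2\int_{d/2}^{d/2+\pi}(aQ+P)$. This is strictly decreasing in $d$. Therefore
$$D:=\frac{1-a}\tau-2\int_{\pi/2}^{3\pi/2}(aQ+P)\,d\theta\ \ge\ 0 .$$

By (2), $D=U_t(0)$, where $U$ is the bounded harmonic function with boundary values $a\operatorname{sgn}\cos\theta$ at $t=0$ and $\operatorname{sgn}\cos\theta$ at $t=\tau$. By symmetry, $U$ vanishes on $\theta=\pm\pi/2$.

Define $k$ by $\Lambda(k)=\tau$. After a similarity, Jacobi's function $\operatorname{sn}(\cdot,k)$ maps the rectangle $\{0<t<\tau,\ |\theta|<\pi/2\}$ onto the upper half-plane. The side $t=0$ goes to $[-1,1]$, the side $t=\tau$ goes to $\{|\xi|\ge1/k\}$, and the segment $\theta=0$ goes to the imaginary axis. At the point corresponding to $iy$,
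$$U=\frac2\pi\Big(a\arctan\frac1y+\arctan ky\Big). \tag{4}$$
Thus $D$ is a positive multiple of $k-a$. We conclude that $a\le k$, that is, $\tau\le\Lambda(a)$.

**Part (3).** Suppose that $h$ maps $A_{\Lambda(a)}$ onto $H_a$, and take $\ell=\operatorname{Re}$ above. Then $D=0$, so equality holds at every step. In particular $d=\pi$, and almost everywhere
$$P_+(1-u_1)+P_-(u_1+1)=2\min(P_+,P_-).$$
Since $P_+\ne P_-$ almost everywhere, $u_1=\pm1$ almost everywhere.

On the closed hexagon, $|x|=1$ implies $|y|\le1$. On the hole, $y=0$. So the boundary values of the bounded harmonic function $\operatorname{Im}h$ lie in $[-1,1]$ almost everywhere. Hence $|\operatorname{Im}h|\le1$, and $h$ is not onto $H_a$.

**Part (2).** Let $\tau=\Lambda(a)$ and
$$h=U+i\,\frac{\sinh t}{\sinh\tau}\sin\theta .$$
By (4) with $k=a$, the function $U$ increases strictly from $a$ to $1$ along $\theta=0$. It decreases strictly from $-a$ to $-1$ along $\theta=\pi$.

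Put $\Delta=\{0<t<\tau,\ 0<\theta<\pi\}$ and $\Delta^*=(-1,1)\times(0,1)$. The boundary values of $h|_\Delta$ go once around $\partial\Delta^*$, weakly monotonically. There are two jumps, from $1+i$ to $-1+i$ and from $-a$ to $a$. These boundary values are an almost everywhere limit of homeomorphisms $\partial\Delta\to\partial\Delta^*$. By the Radó–Kneser–Choquet theorem [4], $h|_\Delta$ is a locally uniform limit of sense-preserving harmonic diffeomorphisms $\Delta\to\Delta^*$.

By Hurwitz's theorem and the maximum principle for the dilatations, such a limit is injective unless its image lies in a line. So $h$ embeds $\Delta$ in $\Delta^*$. At each point of $\partial\Delta$, either $\operatorname{Im}h\to0$, or $\operatorname{Im}h\to1$, or $|U|\to1$. The embedding is therefore proper, and hence onto.

Finally, $h(\bar z)=\overline{h(z)}$. Together with the behaviour on $\theta=0$ and $\theta=\pi$, this shows that $h$ maps $A_\tau$ homeomorphically onto $R_a$. ∎

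## 5. Proof of Theorem 4

In this section $c$ and $C$ denote positive absolute constants.

### 5.1. The conjecture fails for every $\tau$

Consider the harmonic map
$$h=\cosh t\;e^{i\theta}+\epsilon\cosh2t\;e^{-2i\theta}.$$
With $r=\cosh t$ it equals $re^{i\theta}+\epsilon(2r^2-1)e^{-2i\theta}$. This is a $C^1$-small perturbation of the identity on a closed annulus, so $h$ is injective on $\overline{A_\tau}$ for small $\epsilon>0$.

The image of the circle at height $t$ encloses area $\pi(\cosh^2t-2\epsilon^2\cosh^22t)$. Carleman's inequality (see [9, §2]) bounds the modulus of a ring by half the logarithm of the ratio of the two enclosed areas. That ratio is affine invariant. Hence
$$\operatorname{Mod}_{\rm aff}h(A_\tau)\le\frac12\log\frac{\cosh^2\tau-2\epsilon^2\cosh^22\tau}{1-2\epsilon^2}<\log\cosh\tau .$$

### 5.2. Lower bounds

As in [9], we use affine maps to normalize the dilatation. Let $h$ be a sense-preserving harmonic embedding of $A_\tau$ with dilatation $\omega$. For $o\in\mathbb D$, the map $h-\bar o\,\bar h$ has dilatation $(\omega-o)/(1-\bar o\omega)$. Its pointwise distortion is $e^{d(\omega,o)}$, where $d$ is the hyperbolic distance of curvature $-1$. So for every Lipschitz function $v$ equal to $0$ near one end and $1$ near the other,
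$$\frac{2\pi}{\operatorname{Mod}_{\rm aff}h(A_\tau)}\le\int_{A_\tau}e^{d(\omega,o)}|\nabla v|^2\,dA. \tag{5}$$

*The bound $\tau-32$.* Normalize so that $\omega(\tau/2)=0$, and take $o=0$. Write $\omega=\sum c_ne^{nz}$ and $\delta=\min(t,\tau-t)$. Cauchy's estimates give $|\omega-c_0|\le4e^{-\delta}$ where $\delta\ge1$. Comparing with the value at $\tau/2$, we get $|\omega|\le8e^{-\delta}$ there. The same bound is trivial where $\delta<1$. Hence $e^{-d(\omega,0)}\ge1-2|\omega|\ge1-16e^{-\delta}$. Optimizing (5) over functions $v=v(t)$ gives
$$\operatorname{Mod}_{\rm aff}h(A_\tau)\ge\int_0^\tau\min_\theta e^{-d(\omega,0)}\,dt\ge\tau-32 .$$

*Small $\tau$.* Here $o$ must be chosen more carefully.

**Lemma 5.** *For every 1-Lipschitz loop $\gamma:\mathbb R/L\mathbb Z\to(\mathbb D,d)$ there is a point $o$ with $\int_0^Le^{d(\gamma(s),o)}ds\le Ce^{L/4}$.*

*Proof.* In the hyperboloid model, $\cosh d(x,y)$ is the Lorentz product $[x,y]$. Put $Z=\int\gamma\,ds$ and $o=Z/\sqrt{[Z,Z]}$. Then
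$$\Big(\int\cosh d(\gamma(s),o)\,ds\Big)^2=[Z,Z]=\iint\cosh d(\gamma(s),\gamma(s'))\,ds\,ds'.$$
It suffices to bound the double integral by $Ce^{L/2}$.

The function $\rho(s)=d(\gamma(s),\gamma(s+L/2))$ has period $L/2$. We may assume that its maximum is at $s=0$. The hyperbolic plane satisfies Gromov's four-point inequality
$$d_{13}+d_{24}\le\max(d_{12}+d_{34},\ d_{14}+d_{23})+C .$$
Apply it to $\gamma(0),\gamma(s),\gamma(L/2),\gamma(s+L/2)$ with $|s|\le L/4$. This gives $2\rho(s)\le\rho(0)+\rho(s)\le L-2|s|+C$. So for $|r|\le L/2$,
$$d\big(\gamma(s),\gamma(s+\tfrac L2+r)\big)\le\min\big(\tfrac L2-|r|,\ \rho(s)+|r|\big)\le\tfrac L2-\tfrac13(|r|+|s|)+C .$$
The same estimate holds when both parameters of $\gamma$ are shifted by $L/2$. Exponentiate and integrate in $r$ and $s$. ∎

The hyperbolic metric of $A_\tau$ is $\pi|dz|/(\tau\sin(\pi t/\tau))$. By the Schwarz–Pick lemma, $\gamma(s)=\omega(\tau/2+i\tau s/\pi)$ is a 1-Lipschitz loop with $L=2\pi^2/\tau$. Each point with $\tau/3\le t\le2\tau/3$ lies within hyperbolic distance $1$ of the point $\tau/2+i\theta$.

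In (5), take $o$ from Lemma 5 and let $v$ increase linearly across this middle third. The right side of (5) is then at most
$$\frac{3e}\pi\int_0^Le^{d(\gamma(s),o)}ds\le Ce^{\pi^2/(2\tau)} .$$
Thus $\Psi(\tau)\ge ce^{-\pi^2/(2\tau)}$.

### 5.3. A matching example

We use the shear construction of Clunie and Sheil-Small (see [4]). In this subsection $z=x+iy$. For $N\ge2$, define on $S=\{|y|<\pi\}\setminus[0,\log N]$
$$p(z)=\sqrt{\frac{e^z(1-e^z)}{1-e^z/N}} .$$
The rational function $\xi(1-\xi)/(1-\xi/N)$ has degree two and maps each of $[-\infty,0]$ and $[1,N]$ onto $[-\infty,0]$. So the principal square root is holomorphic on $S$, and $\operatorname{Re}p>0$.

Since $p(\bar z)=\overline{p(z)}$, the period of $p\,dz$ around the slit is imaginary. Hence $u=\operatorname{Re}\int_{-\infty}^zp\,dz$ is single-valued. It extends continuously to the slit and is constant there, because $p$ is imaginary on both sides.

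We have $u_x>0$ in $S$. Along each horizontal line, $u\to0$ as $x\to-\infty$. Also $u\to\infty$ as $x\to\infty$, since $p\sim\sqrt N e^{z/2}$. Therefore $h=u+iy$ maps $S$ homeomorphically onto the half-strip $\Sigma=\{x>0,\ |y|<\pi\}$ with one point removed.

Let
$$\Gamma=[0,\log N+1]\cup i[-1,1],\qquad X=\{|y|<\pi\}\setminus\Gamma,\qquad Y=h(X)=\Sigma\setminus h(\Gamma).$$
The hole $h(\Gamma)$ contains two sets that we will use:

- a real segment of length $N$, because $p\ge N$ on $(\log N,\log N+1)$;
- an arc in $\{0<x\le4\}$ joining $y=-1$ to $y=1$, because $|p|\le2e^{x/2}$ for $x\le0$.

To estimate the capacity of $X$, use a test function that equals $1-|y|/\pi$ for $1\le x\le\log N+1$ and vanishes for $x\notin[-1,\log N+2]$. Its Lipschitz constant can be taken independent of $N$. This gives, with an absolute constant $C_0$,
$$\frac{2\pi}{\operatorname{Mod}X}\le\frac2\pi\log N+C_0. \tag{6}$$

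Now let $v\in C_c^\infty(\Sigma)$ equal $1$ on $h(\Gamma)$. For a vector $e=(e_1,e_2)$ put $J(e)=\int(\partial_ev)^2dA$. Apply the Cauchy–Schwarz inequality on lines parallel to $e$. The lines from the real segment to $y=\pi$ give
$$J(e)\ge Ne_2^2/\pi .$$
If $|e_2|\le|e_1|/8$, every line parallel to $e$ through $i[-\frac12,\frac12]$ meets the arc, and these lines give $J(e)\ge e_1^2/4$. Together the two bounds imply
$$J(e)\ge c(e_1^2+Ne_2^2)\quad\text{for all }e .$$

Let $\phi$ be linear with $|\det\phi|=1$, and let $e,e'$ be the columns of $\phi^{-1}$. Then
$$\int|\nabla(v\circ\phi^{-1})|^2dA=J(e)+J(e')\ge2c\sqrt N\,|\det(e,e')|=2c\sqrt N .$$
Hence $\operatorname{Mod}_{\rm aff}Y\le C/\sqrt N$.

For small $\tau$, choose $N$ so that the right side of (6) equals $2\pi/\tau$. Then $\operatorname{Mod}X\ge\tau$ and $N=ce^{\pi^2/\tau}$. Restricting $h$ to an essential subring of modulus $\tau$ gives $\Psi(\tau)\le Ce^{-\pi^2/(2\tau)}$. For $\tau\le1$ bounded away from $0$, this bound follows from §5.1. ∎

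## 6. Higher connectivity

**Proposition.** *There are bounded 4-connected domains $X\subset Y$ such that the inclusion is a homotopy equivalence, but there is no harmonic homeomorphism of $X$ onto $Y$.*

*Proof.* Let $Y$ be a disc with three disjoint closed discs removed. Choose disjoint polygonal crosscuts $\sigma_1,\sigma_2$ as follows. The arc $\sigma_1$ has both ends on the first inner circle and goes around the second. The arc $\sigma_2$ has both ends on the outer circle and cuts off the third.

Remove from $Y$ two thin fingers along each $\sigma_j$, one from each end, so that the gap between their tips is a rectangle. Make the sides of this rectangle that lie on the fingers $\lambda$ times as long as its other sides. Let $X$ be the resulting domain. We arrange that $c_j=\sigma_j\cap X$ is the short midline of the $j$-th rectangle. Both long sides of that rectangle lie on a single boundary component $\Gamma_j$ of $X$, and $\Gamma_1\ne\Gamma_2$. The crosscut $c_j$ separates two of the other three ends of $X$.

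Suppose that $h:X\to Y$ is a harmonic homeomorphism. For some $j$, the component $\Gamma_j$ corresponds to one of the removed discs, say $D$. Since $D$ is convex, $\operatorname{dist}(h,D)$ is subharmonic. It is bounded by $\operatorname{diam}Y$ and tends to $0$ on the long sides of the rectangle. By the maximum principle, its supremum on $c_j$ tends to $0$ as $\lambda\to\infty$, uniformly in $h$.

So for large $\lambda$ the arc $h(c_j)$ lies in a thin round collar of $D$. It then cannot separate any two of the other ends of $Y$, a contradiction. ∎
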